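\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\M}{\mathcal M}\newcommand{\oM}{\overline{M}}
\newcommand{\cC}{\mathcal C}\newcommand{\cS}{\mathcal S}\newcommand{\cD}{\mathcal D}
\newcommand{\U}{\mathrm U}\newcommand{\pl}{\mathrm{pl}}\newcommand{\virt}{\mathrm{virt}}\newcommand{\pt}{\mathrm{pt}}
\newcommand{\db}{\bar\partial}\newcommand{\ep}{\epsilon}
\newcommand{\inv}[2]{[\M^{\mathrm{ss}}_{#1}(#2)]_{\mathrm{inv}}}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
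\DeclareMathOperator{\Coker}{Coker}\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\Herm}{Herm}

\begin{document}

\title{Universal Wall-Crossing in Donaldson Theory\\ for Almost Complex 4-Manifolds with $b^2_+=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a compact, oriented 4-manifold with $b^2_+(X)=1$. Gross, Joyce and Tanaka conjectured that the moduli spaces of $\U(r)$-instantons on $X$, for all $r$ and whether or not they contain reducibles, define classes in the rational homology of $\mathrm{Map}(X,B\U\times\Z)/B\U(1)$, and that these classes change with the metric by Joyce's universal wall-crossing formula. We prove this for every $X$ which admits an almost complex structure, and so for all simply-connected and all symplectic $X$. The proof uses no gluing theory. We replace the Uhlenbeck compactification by a moduli space of monopoles on a bundle of larger rank, modelled on the universal extension of a torsion-free sheaf, and show that the index of a Dirac operator prevents these monopoles from bubbling.
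\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}\label{s1}

{\it Donaldson theory} extracts invariants of a compact, oriented 4-manifold $X$ from moduli spaces of instantons. When $b^2_+(X)=1$ the invariants depend on the Riemannian metric, and a {\it wall-crossing formula} says how. Gross, Joyce and Tanaka \cite[Conjectures 4.2 and 4.15]{GJT} predicted that in every rank these formulae are instances of one identity in a Lie algebra. In outline:
\begin{itemize}
\item[(a)] Put $\M=\mathrm{Map}(X,B\U\times\Z)$ and $\M^\pl=\M/B\U(1)$. Joyce's vertex algebra \cite{Joy2} gives a Lie bracket on $H_*(\M^\pl,\Q)$.
\item[(b)] For each metric $g$ and each $\alpha\in K^0(X)$, the instantons of class $\alpha$ should define an element $\inv\alpha g$ of this Lie algebra. In the absence of reducibles it should be an integral virtual class of the compactified moduli space.
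\item[(c)] The classes for a second metric should be sums of iterated brackets of the classes for $g$, with the universal coefficients of \cite{Joy1}.
\end{itemize}

The algebraic analogues are now theorems. They were proved for quivers in \cite{GJT}, and for curves, surfaces and Fano 3-folds by Joyce \cite{Joy3}, building on Mochizuki \cite{Moch}. See also Karpov--Moreira \cite{KaMo} for K-theory, and Bojko--Kuhn--Liu--Thimm \cite{BKLT} for Calabi--Yau 4-folds.

In gauge theory the obstacle is bubbling. The universal bundle does not extend over the Uhlenbeck compactification, so even the virtual class in (b) needs a definition. Also, reducibles occur in all the strata. The usual approach describes their neighbourhoods by gluing, and this is hard already in rank 2, where it is the subject of the Kotschick--Morgan conjecture \cite{KoMo}. Leness \cite{Len} treats walls with few bubbles, Feehan--Leness \cite{FeLe} treat all rank 2 walls under a gluing hypothesis, and Chen \cite{Chen} uses bubble trees. These works concern Donaldson's polynomials only. Kronheimer's higher rank invariants \cite{Kron} are defined when reducibles can be avoided.

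Our main result, Theorem \ref{main}, proves (b) and (c) in all ranks whenever $X$ has an almost complex structure. This holds if $b^1(X)=0$, or if $X$ is symplectic, or if $b^1(X)$ is even and $b^2_-(X)>0$. Here is a sketch of the proof.
\begin{itemize}
\item[(i)] Let $E$ be a torsion-free sheaf on a projective surface, and $G$ a bundle with $\Hom(E,G)=\Ext^2(E,G)=0$. Put $U=\Ext^1(E,G)^*$. The universal extension $0\to G\otimes U\to W\to E\to0$ is locally free, so one may study the bundle $W$ and the map $\sigma\colon G\otimes U\to W$ in place of $E$. In Section \ref{s32} we write down elliptic equations on $X$ which imitate this. One of them fixes the $L^2$ Gram matrix of $\nabla\sigma$ to be $\zeta\cdot\mathrm{id}_U$. For $\zeta=0$ the solutions are the instantons.
\item[(ii)] For small $\zeta>0$ the moduli space is {\it compact}. The reason is that $\partial\sigma$ embeds $U$ in the cokernel of an injective Dirac operator. This cokernel has the same dimension as $U$, and a bubble would make it smaller. This is proved in Section \ref{s4}, and is the main new idea.
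\item[(iii)] We then have a smooth Fredholm problem with compact zero set, compatible with direct sums. In Section \ref{s5} we break its $\U(U)$ symmetry to a maximal torus. All walls then become circle fixed loci, and each contributes one Lie bracket.
\end{itemize}

Several ingredients are borrowed. The extension in (i) is the Serre construction. The equations are a variant of the non-abelian monopole equations \cite{FeLe,PiTy}, with a large mass term as in Taubes \cite{Tau2}, and $\zeta$ plays the part of the moment map parameter which resolves the ADHM moduli space \cite{Naka,NeSc}. We make $G$ by grafting instantons as in Taubes \cite{Tau1}. Step (iii) adapts the flags of \cite{Joy3,Moch} and the passage to a maximal torus in \cite{GJT,Mart}.

We should say what is not proved. We do not treat 4-manifolds with no almost complex structure. The conjecture assumes a virtual class for the compactified moduli space without defining one, so its construction is part of our theorem. It uses a homotopy class of almost complex structures, just as the Gieseker compactification uses a complex structure. We show that it recovers the classical invariants, but we do not compare it with the algebraic classes of \cite{Joy3}, and we do not compute the classes of rank 1.

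\section{Background on instantons, Lie algebras and virtual classes}\label{s2}

Throughout, $X$ is a compact, connected, oriented smooth 4-manifold without boundary, with $b^2_+(X)=1$. (Co)homology is over $\Q$ unless we say otherwise. We write $\|\cdot\|_m$ for the $L^m$ norm and $\|\cdot\|$ for the $L^2$ norm. By Kato's inequality the Sobolev bound $\|\xi\|_4\le C(\|\nabla\xi\|+\|\xi\|)$ holds with $C$ independent of the unitary connection.

\subsection{Instantons and their limits}

\begin{dfn}
A {\it structure} on $X$ is a triple $p=(g,J,\omega)$ of a metric $g$, an orthogonal almost complex structure $J$ inducing the orientation, and a self-dual harmonic 2-form $\omega$ with $\int_X\omega^2=1$. Write $\Omega$ for the Hermitian form of $(g,J)$, so that $\Lambda^2_+\otimes\C=\Lambda^{2,0}\oplus\C\Omega\oplus\Lambda^{0,2}$. We assume no relation between $\Omega$ and $\omega$. Any path of metrics starting at $g$ lifts to a path of structures starting at $p$. Below, $P$ is a smooth family of structures over a compact interval, which may be a point.

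For $\alpha\in K^0(X)$ of rank $r(\alpha)>0$ put
\[
\mu_p(\alpha)=\frac{c_1(\alpha)\cdot[\omega]}{r(\alpha)},\qquad \kappa(\alpha)=\frac{c_1(\alpha)^2}{2r(\alpha)}-\mathrm{ch}_2(\alpha).
\]
Let $\cC$ be the set of $\alpha$ with $r(\alpha)>0$ and $\kappa(\alpha)\ge0$. Let $\pt\in K^0(X)$ have $r=c_1=0$ and $\mathrm{ch}_2=1$.

An {\it instanton} is a Hermitian bundle $E$ with a unitary connection $A$ such that $F_A^+=-2\pi i\lambda\,\omega\,\mathrm{id}_E$ for some $\lambda\in\R$. Then $\lambda=\mu_p([E])$ and $[E]\in\cC$. Write $M_\alpha(p)$ for the moduli space of instantons of class $\alpha$. Its Uhlenbeck compactification is $\oM_\alpha(p)=\coprod_{k\ge0}M_{\alpha+k\pt}(p)\times\mathrm{Sym}^kX$. We use this in rank 1 too, where $\alpha$ itself need not be the class of a bundle.
\end{dfn}

We need Uhlenbeck's compactness theorem in the following form.

\begin{prop}\label{uhl}
Let $A_i$ be unitary $L^6_1$ connections on $W$, with $F^+_{A_i}$ bounded in $L^\infty$ for a convergent sequence of metrics. Then there are $x_1,\dots,x_k\in X$, not necessarily distinct, and an $L^6_1$ connection $A'$ on a bundle of class $[W]+k\pt$, such that modulo gauge a subsequence converges to $A'$ weakly in $L^6_{1,\mathrm{loc}}$ away from the $x_j$.
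\end{prop}

The proof is the usual one \cite[Section 4.4]{DoKr}, \cite[Section 3]{Kron}. The energy is bounded by Chern--Weil theory. On balls of small energy, Coulomb gauges \cite{Uhl1} and ellipticity of $d^*+d^+$ give $L^6_1$ bounds. The limit extends over the $x_j$ in $L^2_1$ by \cite{Uhl2}, and so in $L^6_1$. As $F^+$ does not concentrate, the lost energy is $8\pi^2k$.

\begin{lem}\label{finite}
If $\alpha_1,\dots,\alpha_k\in\cC$ have the same slope $\mu_p$, then $\alpha=\sum\alpha_i$ lies in $\cC$. For given $\alpha$ and $P$ there are finitely many such tuples with $p\in P$.
\end{lem}

\begin{proof}
Put $\xi_i=c_1(\alpha_i)/r(\alpha_i)-c_1(\alpha)/r(\alpha)$. Then $\kappa(\alpha)=\sum\kappa(\alpha_i)-\frac12\sum r(\alpha_i)\xi_i^2$. The $\xi_i$ lie in $[\omega]^\perp$, which is negative definite, uniformly in $p\in P$. So $\kappa(\alpha)\ge0$, and the $\xi_i$ and $\kappa(\alpha_i)$ are bounded.
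\end{proof}

Call a finite set $\cS\subset\cC$ {\it saturated} for $P$ if $\beta,\gamma\in\cS$ whenever $\beta,\gamma\in\cC$, $\beta+\gamma\in\cS$ and $\mu_p(\beta)=\mu_p(\gamma)$ for some $p\in P$. By induction on the rank, every $\alpha\in\cC$ lies in a saturated set.

\subsection{The Lie algebra}

For families $E,E'$ of K-theory classes on $X$, write $\Ext(E,E')$ for the index bundle of
\[
\db+\db^*\colon\ (\Omega^{0,0}\oplus\Omega^{0,2})(E^*\otimes E')\longrightarrow\Omega^{0,1}(E^*\otimes E'),
\]
and $\chi(E,E')$ for its rank. Then $\Theta=\Ext(E,E')^*+\Ext(E',E)$ is the index bundle of the instanton deformation complex on $\Hom(E',E)$.

Let $\M_\alpha$ be the component of $\M=\mathrm{Map}(X,B\U\times\Z)$ of class $\alpha$, and $\M^\pl_\alpha$ its homotopy quotient by the tensor action of $B\U(1)$. With the class $\Theta$ and the signs $(-1)^{\chi(\beta,\gamma)}$, the homology $H_*(\M)$ is a graded vertex algebra; see Joyce \cite{Joy2}, \cite[Sections 2.3 and 4.5]{GJT} and Gross--Upmeier \cite{GrUp}. If $r(\alpha)\ne0$ then $H_*(\M^\pl_\alpha)$ is the quotient of $H_*(\M_\alpha)$ by the image of the translation operator, by the Leray--Hirsch theorem. Hence
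\[
\mathfrak L=\bigoplus_{r(\alpha)>0}\mathfrak L_\alpha,\qquad\mathfrak L_\alpha=H_{2-2\chi(\alpha,\alpha)}(\M_\alpha^\pl),
\]
is a Lie algebra. It is the positive rank part of $\check H_0(\M^\pl)$ in \cite{GJT}. Explicitly, lift $a\in\mathfrak L_\beta$ and $b\in\mathfrak L_\gamma$ to $H_*(\M)$. Then for $\Upsilon\in H^*(\M^\pl_{\beta+\gamma})$ we have
\begin{equation}\label{bracket}
\langle[a,b],\Upsilon\rangle=(-1)^{\chi(\beta,\gamma)}\Res_z\bigl\langle a\boxtimes b,\ e_z(\Theta)\cup\Upsilon(E\otimes\mathcal L+E')\bigr\rangle,
\end{equation}
where $\mathcal L\to B\U(1)$ has $c_1(\mathcal L)=z$, and $e_z(\Theta)=\sum_iz^{\rank\Theta-i}c_i(\Theta)$.

\subsection{Wall-crossing coefficients}

A {\it slope function} is the ratio of a real additive function to the rank. Given two of them, $\mu$ and $\tilde\mu$, and classes $\alpha_1,\dots,\alpha_k$ of positive rank, Joyce \cite[Definition 4.4]{Joy1} defines $U(\alpha_1,\dots,\alpha_k;\mu,\tilde\mu)\in\Q$; see also \cite[Section 3.5]{GJT}. This depends only on how $\mu$ and $\tilde\mu$ order the sums of consecutive $\alpha_i$. For a family $x=(x_\alpha)$ in a Lie algebra, we write
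\begin{equation}\label{transform}
(\mathbf U_{\mu,\tilde\mu}\,x)_\alpha=\sum_{k\ge1,\ \alpha_1+\dots+\alpha_k=\alpha}U(\alpha_1,\dots,\alpha_k;\mu,\tilde\mu)\,x_{\alpha_1}*\dots*x_{\alpha_k}
\end{equation}
in the universal enveloping algebra, when the sum is finite. We use these properties.
\begin{itemize}
\item[(U1)] $U(\alpha_1;\mu,\tilde\mu)=1$. Also $\mathbf U_{\mu,\mu}=\mathrm{id}$ and $\mathbf U_{\hat\mu,\tilde\mu}\circ\mathbf U_{\mu,\hat\mu}=\mathbf U_{\mu,\tilde\mu}$, as identities for the coefficient of each tuple \cite[Theorem 4.8]{Joy1}.
\item[(U2)] For a fixed tuple and $\tilde\mu$ close enough to $\mu$, both $U(\alpha_1,\dots,\alpha_k;\mu,\tilde\mu)$ and $U(\alpha_1,\dots,\alpha_k;\tilde\mu,\mu)$ vanish unless $\mu(\alpha_1)=\dots=\mu(\alpha_k)$. This is the vanishing for dominant stability conditions in \cite[Section 3.5]{GJT}, since we may replace $\tilde\mu$ by the lexicographically ordered pair $(\mu,\tilde\mu)$, which $\mu$ dominates.
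\item[(U3)] The sum \eqref{transform} is a combination of iterated commutators \cite[Theorem 5.4]{Joy1}.
\item[(U4)] If $\mu(\beta)>\mu(\gamma)$ and $\tilde\mu(\beta)<\tilde\mu(\gamma)$ then $U(\beta,\gamma;\mu,\tilde\mu)=1=-U(\gamma,\beta;\mu,\tilde\mu)$, directly from the definition.
\end{itemize}

\begin{lem}\label{tree}
Let $\alpha_1,\dots,\alpha_k\in\cC$ and $p,\tilde p\in P$ with $U(\alpha_1,\dots,\alpha_k;\mu_p,\mu_{\tilde p})\ne0$. Then $\alpha=\sum\alpha_i$ lies in $\cC$, and any saturated set containing $\alpha$ contains every $\alpha_i$.
\end{lem}

\begin{proof}
Subdivide the interval from $p$ to $\tilde p$ so that (U2) applies on each part, to every grouping of our tuple into consecutive blocks. By (U1) we can then reach $\alpha$ from $\alpha_1,\dots,\alpha_k$ by repeatedly adding classes which have equal slope at some point of $P$. Now use Lemma \ref{finite}.
\end{proof}

\subsection{Virtual classes of Fredholm problems}

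Let $K$ be a compact Lie group. A {\it Fredholm problem} is a smooth equivariant Fredholm section $f$ of a Banach bundle over a Banach $K$-manifold $Y$, with an orientation, and a compact, open, invariant subset $Z$ of $f^{-1}(0)$. Choose a finite rank equivariant bundle $O$ mapping to the target and spanning the cokernels along $Z$. Near $Z$, the pairs $(y,o)$ with $f(y)=o$ form a finite-dimensional $K$-manifold, called a {\it reduction}, in which a section of $O$ cuts out $Z$.

If $K$ acts freely on $Z$, the localized Euler class of $O$ is the virtual class $[Z/K]_\virt\in H_*^K(Y,\Z)$. It is independent of $O$, multiplicative under products, and unchanged in families whose total zero set is compact and free. See for example \cite{CMS}. If $Z$ is not compact, the same construction defines $\int_{[Z/K]_\virt}\Upsilon$ for classes $\Upsilon$ with support meeting $Z$ in a compact set.

\begin{prop}\label{circle}
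Let $K=K'\times S^1$ be a torus acting on a family of Fredholm problems $Z_s$, for $|s|\le s_0$, with compact union $Z$. Suppose $K'$ acts freely on $Z$, that $K$ acts freely off the fixed locus $Z^{S^1}$, and that $Z^{S^1}$ misses $Z_{\pm s_0}$. Suppose $S^1$ acts with weight one normal to the fixed problem, and let $N$ be the index bundle of the normal linearization. Then for $\Upsilon\in H_K^*(Y)$,
\[
\int_{[Z_{s_0}/K]_\virt}\Upsilon-\int_{[Z_{-s_0}/K]_\virt}\Upsilon=\Res_z\int_{[Z^{S^1}/K']_\virt}\frac{\Upsilon}{e_z(N)},
\]
where virtual tangent spaces are oriented by $\R_s\oplus\mathrm{Lie}(S^1)\oplus T(Z_s/K)=T(Z^{S^1}/K')\oplus N$.
\end{prop}

\begin{proof}
Take a reduction of the family and divide by $K'$. Apply Kalkman's localization formula for manifolds with boundary \cite{Kalk} to the product of $\Upsilon$ and the pullback of the Thom class of $O$, which has compact support. The fixed submanifold is a reduction of the fixed problem. On it the Thom class of $O$ is that of its fixed part times the Euler class of its moving part, and $N$ is the normal bundle minus this moving part.
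\end{proof}

\section{The main results}\label{s3}

\subsection{Invariants and their wall-crossing formula}

To compare with classical invariants we recall how these are computed \cite[Section 9.2]{DoKr}.

\begin{dfn}
Let $X'\subseteq X$ be a compact submanifold of codimension 0, and let $\Upsilon\in H^*(\M^\pl_\alpha)$ be pulled back from $\mathrm{Map}(X',B\U\times\Z)/B\U(1)$. Then $\Upsilon$ gives a class on the stack of unitary connections of rank $r(\alpha)$ on $X'$, with scalar automorphisms divided out. A {\it representative} of $\Upsilon$ is a lift of this class to cohomology with support in a closed set $\Sigma$. A point of $\oM_\alpha(p)$ {\it meets} the representative if it has a bubble in $X'$, or restricts on $X'$ to a point of $\Sigma$.
\end{dfn}

The next theorem is \cite[Conjecture 4.2(i), (ii)]{GJT} for Donaldson theory. It is proved in Section \ref{s5}.

\begin{thm}\label{main}
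For each structure $p$ on $X$ and each $\alpha\in K^0(X)$ of positive rank there is a canonical class $\inv\alpha p\in\mathfrak L_\alpha$, which is zero unless $\alpha\in\cC$. These have the following properties.
\begin{itemize}
\item[{\rm(i)}] Suppose $\oM_\alpha(p)$ contains no reducibles. Then $\inv\alpha p$ is the image of the integral virtual class of the compact moduli space of solutions of \eqref{eq1}--\eqref{eq3} near the split solutions, for one colour, $\varphi=0$ and small $\zeta>0$. As $\zeta\to0$ these solutions subconverge to points of $\oM_\alpha(p)$. In particular $\inv\alpha p=0$ if $\oM_\alpha(p)=\varnothing$.
\item[{\rm(ii)}] If $p$ and $\tilde p$ are joined by a path of structures, then
\begin{equation}\label{wcf}
\inv\alpha{\tilde p}=\sum_{\substack{k\ge1,\ \alpha_1,\dots,\alpha_k\in\cC:\\ \alpha_1+\dots+\alpha_k=\alpha}}U(\alpha_1,\dots,\alpha_k;\mu_p,\mu_{\tilde p})\,\inv{\alpha_1}p*\dots*\inv{\alpha_k}p,
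\end{equation}
with finitely many nonzero terms. By {\rm(U3)} this is an identity in the Lie algebra $\mathfrak L$.
\item[{\rm(iii)}] Suppose $\oM_\alpha(p)$ contains no reducibles. Let $\Upsilon_1,\dots,\Upsilon_l$ have representatives such that no point of $\oM_\alpha(p)\setminus M_\alpha(p)$ meets all of them, so that $\Upsilon=\Upsilon_1\cup\dots\cup\Upsilon_l$ has compact support on $M_\alpha(p)$. Then
\[
\bigl\langle\inv\alpha p,\Upsilon\bigr\rangle=\int_{[M_\alpha(p)]_\virt}\Upsilon,
\]
where $M_\alpha(p)$ is oriented by $J$ as in Section {\rm\ref{s51}}. In particular, if $\oM_\alpha(p)=M_\alpha(p)$ then $\inv\alpha p$ is the usual virtual class.
\end{itemize}
\end{thm}

\begin{rem}
(a) By (ii) and (U1), for a fixed homotopy class of $J$ the invariants depend on the metric only through $[\omega]$.

(b) Let $X$ be simply-connected, $r(\alpha)=2$, $c_1(\alpha)$ not divisible by 2, and $g$ generic. The dimension count of \cite[Section 9.2]{DoKr} gives representatives as in (iii) for the slant products of $c_2-\frac14c_1^2$ with surfaces in $X$. So, up to orientation conventions, Donaldson's $\mathrm{SO}(3)$ polynomials are pairings with $\inv\alpha p$. Here \eqref{wcf} writes each wall-crossing term as a sum of brackets of rank 1 classes. It is the analogue of the formula of Ellingsrud--G\"ottsche \cite{ElGo}, with these classes in place of Hilbert schemes.
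\end{rem}

\subsection{The extension equations}\label{s32}

On $(1,0)$-forms with values in a bundle with unitary connection, define $Qb=(i\Lambda\,db,\partial b)\in\Omega^{0,0}\oplus\Omega^{2,0}$, where $\Lambda$ is contraction with $\Omega$. Thus $Qb$ records the $\Omega$ and $(2,0)$ parts of $d^+b$. Let $D=Q^*$. It has the symbol of $\partial+\partial^*$, the conjugate of $\db+\db^*$. So its index bundle on $\Hom(G,E)$ is $\Ext(E,G)^*$.

Up to terms of order zero, $\sqrt2D$ and $\sqrt2(\db+\db^*)$ are Dirac operators on {\it positive} spinors. So for either operator $\mathsf D=D$ or $\db+\db^*$ the Weitzenb\"ock formula reads
\begin{equation}\label{weitz}
\mathsf D^*\mathsf D=\tfrac12\nabla^*\nabla+(\text{a term linear in }F^+)+(\text{lower order terms}),
\end{equation}
where the coefficients of the last terms do not involve the connection. It is essential that $F^-$ does not appear.

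\begin{dfn}
Let $\cS$ be saturated for $P$. Let $G$ be a Hermitian bundle of rank 2 with a smooth unitary connection, and put $n(\alpha)=-\chi(\alpha,G)$. This is additive in $\alpha$, and
\begin{equation}\label{drop}
n(\alpha+k\pt)=n(\alpha)-2k.
\end{equation}
We call $G$ {\it ample} for $(\cS,P)$ if $n>0$ on $\cS$, and $D$ is injective on $\Hom(G,E)$ for all $E\in M_{\alpha+k\pt}(p)$ with $\alpha\in\cS$, $k\ge0$ and $p\in P$.
\end{dfn}

\begin{prop}\label{ample}
Every $p_0\in P$ has a neighbourhood in $P$ for which an ample $G$ exists.
\end{prop}

\begin{dfn}\label{equations}
Fix $t>0$ and one or two ample bundles $G_c$, with functions $n_c$. We call the index $c$ a {\it colour}. The second colour is only needed to show that our invariants do not depend on $G$.

For $\alpha\in\cS$ put $U_c=\C^{n_c(\alpha)}$ and $V=\bigoplus_cG_c\otimes U_c$, with its fixed connection. The letter $v$ always denotes a vector in one of the $U_c$, regarded as a parallel map $G_c\to V$.

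A {\it configuration of level} $k\ge0$ consists of a unitary $L^6_1$ connection $A$ on a bundle $W$ with $[W]=\alpha+k\pt+[V]$, and $L^6_2$ sections
\[
\Phi=(\sigma,\rho),\qquad\sigma\in\Omega^{0,0}(\Hom(V,W)),\quad\rho\in\Omega^{0,2}(\Hom(V,W)).
\]
Put $h=1-\sigma^*\sigma$, $\Pi=1-\sigma\sigma^*$ and $w=\sigma^*\rho$, so that $\Pi\sigma=\sigma h$. We collect $w$, $w^*$ and $h$ as the three components of the self-dual form $u=w-w^*-ih\Omega$ with values in $\End V$. Define a Hermitian form on each $U_c$ by
\[
q(v)=\|\nabla\sigma v\|^2+\|\nabla\rho v\|^2+\|\rho v\|^2.
\]
Given $\lambda\in\R$, a bounded Hermitian endomorphism $\varphi$ of $W$, and $\zeta=(\zeta_c)$, the {\it extension equations} are
\begin{align}
\db\sigma+\db^*\rho&=0,\label{eq1}\\
F_A^+&=\sigma F_V^+\sigma^*+t\bigl(\rho\sigma^*-\sigma\rho^*-i\sigma h\sigma^*\Omega\bigr)-2\pi i\,\Pi(\lambda-\varphi)\Pi\,\omega,\label{eq2}\\
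q(v)&=\zeta_c|v|^2\quad\text{for }v\in U_c.\label{eq3}
\end{align}

Let $\lambda_0=1+\max_{\cS\times P}|\mu_p(\beta)|$. For $0<\eta\le1$, an {\it $\eta$-solution} is a solution of \eqref{eq1}--\eqref{eq2}, of any level and for any $p\in P$, such that for all $v$
\begin{equation}\label{bounds}
\sup|\Phi v|^2\le3|v|^2,\quad q(v)\le\eta|v|^2,\quad\|h\|\le\eta,\quad\|\varphi\|_\infty\le\eta,\quad|\lambda|\le\lambda_0.
\end{equation}
The basic examples are the {\it split solutions}: $W=E\oplus V$ with $E$ an instanton, $\sigma$ the inclusion, and $\rho=\varphi=0$. These have $|\Phi v|^2=2|v|^2$.

A configuration is a {\it direct sum} if $\Phi$ is block diagonal for orthogonal splittings $W=W'\oplus W''$ and $U_c=U'_c\oplus U''_c$, the first being parallel. The {\it class} of the summand $(W',U')$ is $[W']-[V']$. Finally, define an elliptic operator by
\[
\cD_c(\xi,b)=(D\xi+\sigma b,\ Qb-\sigma^*\xi),
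\]
for $\xi\in(\Omega^{0,0}\oplus\Omega^{2,0})(\Hom(G_c,W))$ and $b\in\Omega^{1,0}(\Hom(G_c,V))$, acting from $L^2_1$ to $L^2$. Its index bundle is $\Ext(W-V,G_c)^*$, so its index is $-n_c(\alpha+k\pt)$.
\end{dfn}

\begin{thm}\label{compact}
There is $t_0$ such that for $t\ge t_0$ the following hold for all $\eta$-solutions, if $\eta$ is small enough. The bound on $\eta$ is locally uniform in $t$.
\begin{itemize}
\item[{\rm(a)}] We have $\sup|\Phi v|^2\le\frac52|v|^2$, $|\lambda|\le\lambda_0-\frac12$, and $\|uv\|_{4/3}\le q(v)^{1/2}$.
\item[{\rm(b)}] $\cD_c$ is injective. If $q$ is positive definite on $U_c$, then the level is zero, and $v\mapsto(\partial\sigma v,0)$ induces an isomorphism $U_c\to\Coker\cD_c$.
\item[{\rm(c)}] Suppose $q$ is positive definite on every $U_c$. Then each nonzero summand $(W',U')$ has class $\beta\in\cS$, and $\dim U'_c=n_c(\beta)$.
\item[{\rm(d)}] Any sequence of $\eta$-solutions with $\|\nabla\varphi\|_6$ bounded, and with $q$ uniformly positive definite on some $U_c$, has a subsequence whose configurations converge strongly on $X$ modulo gauge.
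\end{itemize}
\end{thm}

\section{Proofs of Proposition \ref{ample} and Theorem \ref{compact}}\label{s4}

\subsection{Proof of Proposition \ref{ample}}

If $D\xi=0$ then \eqref{weitz} gives $\Delta|\xi|^2\le C|\xi|^2$, and so $\sup|\xi|\le C\|\xi\|$, where $C$ depends only on a bound for $F^+$. So along an Uhlenbeck convergent sequence, kernel elements of unit norm subconverge to a kernel element of unit norm, locally uniformly away from the bubbles. Hence ampleness is open in $p$, and we may take $P=\{p_0\}$.

Consider the standard instanton of scale $\nu$ on $\R^4$ in singular gauge. The Dirac operator on negative spinors with values in its dual bundle has the zero mode \cite{tHoo}
\[
\psi_\nu(x)=\frac{x\cdot a}{|x|\,(\nu^2+|x|^2)^{3/2}},\qquad|\psi_\nu|\le C|x|^{-3},\quad|\nabla\psi_\nu|\le C|x|^{-4}.
\]
Here $a$ is a unitary isomorphism from $\C^2$ to the positive spinors, and a constant gauge transformation changes it to any other. Note that $\psi_0$ is a multiple of the fundamental solution of the flat Dirac operator.

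Choose distinct points $x_j\in X$ and such isomorphisms $a_j$ at $x_j$, for $j\ge1$, dense in the bundle of all choices. Let $G_{N,\nu}$ be the trivial bundle with these instantons grafted in at $x_1,\dots,x_N$, in normal coordinates and with cutoffs independent of $\nu$. Its $F^+$ is bounded as $\nu\to0$, since the metric is Euclidean up to $O(|x|^2)$ and the curvature is $O(|x|^{-2})$. We have $n(\alpha)=Nr(\alpha)-2\chi(\alpha,\C)$, which is positive on $\cS$ for large $N$. Let $k_0=\max_\cS\kappa$, which bounds the number of bubbles.

Fix a large $N$, and suppose $G_{N,\nu}$ fails to be ample along a sequence $\nu\to0$. Then there are instantons $E_\nu$ and unit kernel elements $\xi_\nu$. They subconverge to an instanton $E$ and a unit kernel element $\xi$ for $\Hom(\C^2,E)$. Suppose $x_j$ is not a bubble point of the $E_\nu$, and let $e$ be a smooth section of $E$ supported close to $x_j$. There $Q$ differs from a multiple of the flat operator by $O(|x|)\nabla+O(1)$, so $|Q(\psi_\nu\otimes e)|\le C|x|^{-3}$, which is integrable. By dominated convergence and then Stokes' theorem,
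\[
0=\lim_{\nu\to0}\int_X\langle\xi_\nu,Q(\psi_\nu\otimes e)\rangle=\int_{X\setminus x_j}\langle\xi,Q(\psi_0\otimes e)\rangle=C'\langle\xi(x_j),a_j\otimes e(x_j)\rangle
\]
with $C'\ne0$. So $\xi(x_j)\perp a_j\otimes E_{x_j}$ for all but at most $k_0$ of the $j\le N$.

If this happens for all large $N$, pass to a limit again as $N\to\infty$. We get a unit kernel element with $\xi(x_j)\perp a_j\otimes E_{x_j}$ for all but finitely many $j$. The $(x_j,a_j)$ are dense, and unitary isomorphisms span all linear maps. So $\xi=0$, a contradiction. \qed

\subsection{Limits of $\eta$-solutions}

From now on $C$ denotes constants independent of $t$ and of the solution, and $C_t$ constants which may depend on $t$. A {\it null sequence} is a sequence of $\eta_i$-solutions with $\eta_i\to0$, where $t$ is fixed, or varies in a compact interval. To prove (a)--(c) it is enough to show that they hold eventually along every null sequence. We omit the index $i$, and write $o(1)$ for quantities which tend to zero along the sequence, uniformly in $v$.

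By \eqref{eq2} and $\Pi\sigma=\sigma h$, we have
\begin{equation}\label{curv}
\begin{split}
d^+\nabla\sigma=F_A^+\sigma-\sigma F_V^+={}&t\rho(1-h)-t\sigma w^*-it\sigma h(1-h)\Omega\\
&-\sigma F_V^+h-2\pi i\,\Pi(\lambda-\varphi)\sigma h\,\omega.
\end{split}
\end{equation}
Put $\mathsf e=|\nabla\Phi|+|\rho|+|h|$. From \eqref{eq2}, and from \eqref{eq1}, \eqref{weitz} and \eqref{curv}, we get
\begin{equation}\label{lap}
|F_A^+|\le C+C_t(|\rho|+|h|)\le C_t,\qquad|\nabla^*\nabla\Phi|\le C_t\mathsf e.
\end{equation}
For the second bound, note that $\db+\db^*$ has no term of order zero in $\sigma$.

Let $\Gamma$ be the Green's function of $\Delta+1$ on functions. It is positive, and comparable to $\mathrm{dist}(x,y)^{-2}$. By \eqref{lap} we have $(\Delta+1)|\Phi|^2+|\nabla\Phi|^2\le C_t$. Integrating against $\Gamma$ gives
\begin{equation}\label{green}
\sup_X\,\Gamma*\mathsf e^2\le C_t.
\end{equation}

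\begin{lem}\label{limit}
Any sequence of $\eta$-solutions has a subsequence converging to an $\eta$-solution, where $A$ converges as in Proposition {\rm\ref{uhl}}, $\Phi$ converges in $C^1_{\mathrm{loc}}$ away from the bubbles, and $q$ converges. The level goes up by the number of bubbles. The limit of a null sequence is split.
\end{lem}

\begin{proof}
Apply Proposition \ref{uhl}, and take a weak-$*$ limit of $\varphi$. Away from the bubbles $\Phi$ is locally bounded in $L^6_2$ by \eqref{eq1}, so the equations pass to the limit. The limit $\Phi$ is bounded and lies in $L^2_1$, so it solves \eqref{eq1} weakly on $X$ and lies in $L^6_2$. By \eqref{green} the integral of $|\nabla\Phi|^2$ over a ball of radius $\delta$ is at most $C_t\delta^2$, so $q$ converges. For a null sequence the limit has $q=h=\varphi=0$, so $\rho=0$ and $\sigma$ is a parallel isometric embedding.
\end{proof}

\subsection{Proof of Theorem \ref{compact}(a)}\label{s43}

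Consider a null sequence. The bound on $\lambda$ follows from Lemma \ref{limit}. By \eqref{green} and Cauchy--Schwarz on a ball of radius $\delta$, we have $\Gamma*\mathsf e\le C_t\delta+C(\delta)\|\mathsf e\|$. Since $\|\mathsf e\|\to0$, this gives $\sup\Gamma*\mathsf e\to0$. Now \eqref{lap} implies
\[
(\Delta+1)|\Phi v|^2\le(2+C_t\mathsf e)|v|^2,\qquad(\Delta+1)|\rho|^2+2|\nabla\rho|^2\le C_t\mathsf e.
\]
The first gives the bound on $\Phi v$. From the second we record that
\begin{equation}\label{small}
\sup_X\,\Gamma*\bigl(\mathsf e+|\nabla\rho|^2\bigr)\longrightarrow0.
\end{equation}

Next put $\theta=\sigma^*\nabla\sigma$, so that $\theta+\theta^*=-\nabla h$. By \eqref{eq1}, $\theta^{0,1}=-\sigma^*\db^*\rho$ and $\theta^{1,0}=-\partial h+(\partial^*\rho^*)\sigma$. Writing $Tu=\partial h+\db^*w-\partial^*w^*$, the Leibniz rule gives
\begin{equation}\label{theta}
\theta=-Tu+R_1,\qquad|R_1v|\le C\bigl(|\nabla\sigma|\,|\rho v|+|\rho|\,|\nabla\sigma v|\bigr).
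\end{equation}
Also $d^+\theta=(\nabla\sigma^*\wedge\nabla\sigma)^++\sigma^*d^+\nabla\sigma$, so by \eqref{curv}
\[
d^+\theta=tu-F_V^+h+R_2,\qquad|R_2v|\le C_t\bigl(|\nabla\sigma|\,|\nabla\sigma v|+|u|\,|uv|\bigr).
\]
With $Lu=d^+Tu-F_V^+h$, these combine to give
\begin{equation}\label{mass}
(L+t)(uv)=d^+(R_1v)-R_2v.
\end{equation}

Here we treat $wv$, $w^*v$ and $hv$ as independent components. Then $L$ is a linear operator on self-dual forms with values in $\Hom(G_c,V)$, and it does not depend on the solution or on $t$. Its symbol is that of $\frac12\Delta$ on the $(2,0)$ and $(0,2)$ components, and of $\frac14\Delta$ on the $\Omega$ component. By G\aa rding's inequality $L+t$ is invertible for large $t$, and we take $t_0$ large enough for this. The inverse of its adjoint maps $L^4$ to $L^4_2\subset L^\infty\cap L^4_1$. So by duality and H\"older's inequality,
\[
\|uv\|_{4/3}\le C_t\bigl(\|R_1v\|_{4/3}+\|R_2v\|_1\bigr)\le C_t\bigl(\|\nabla\sigma\|+\|\rho\|_4\bigr)q(v)^{1/2}+C_t\|u\|_4\|uv\|_{4/3}.
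\]
As $\|\nabla\sigma\|$, $\|\rho\|_4$ and $\|u\|_4$ tend to zero, we conclude that
\begin{equation}\label{usmall}
\|uv\|_{4/3}+\|R_1v\|_{4/3}\le o(1)\,q(v)^{1/2}.
\end{equation}
This proves (a).

\subsection{Proof of Theorem \ref{compact}(b), (d)}

We continue with a null sequence. The first lemma says that for large $t$, most of $q(v)$ comes from $\partial\sigma v$.

\begin{lem}\label{mostly}
We have $\|\db\sigma v\|^2+\|\nabla\rho v\|^2+\|\rho v\|^2\le(C/t+o(1))\,q(v)$.
\end{lem}

\begin{proof}
By \eqref{curv}, the $(0,2)$ part of $d\nabla\sigma v$ is $t\rho v$, with an error at most $C_t|uv|$. It differs from $\db\db\sigma v$ by the Nijenhuis tensor applied to $\partial\sigma v$. By \eqref{eq1} we have $\|\db\sigma v\|^2=-\langle\db\db\sigma v,\rho v\rangle$. So by \eqref{usmall},
\begin{align*}
\|\db\sigma v\|^2+t\|\rho v\|^2&\le C\|\partial\sigma v\|\,\|\rho v\|+C_t\|uv\|_{4/3}\|\rho v\|_4\\
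&\le\tfrac t2\|\rho v\|^2+(C/t+o(1))\,q(v).
\end{align*}
Now apply \eqref{weitz} to $(0,\rho v)$, and use \eqref{eq1} and \eqref{lap}. This gives
\[
\|\nabla\rho v\|^2\le C\|\db\sigma v\|^2+C\|\rho v\|^2+C_t\|\mathsf e\|\,\|\rho v\|_4^2,
\]
and the lemma follows.
\end{proof}

\begin{lem}\label{gap}
There is $C_0$, independent of $t$, such that $\|(\xi,b)\|_{L^2_1}\le C_0\|\cD_c(\xi,b)\|$ eventually along every null sequence.
\end{lem}

\begin{proof}
By \eqref{weitz} and \eqref{lap} we have $\|\nabla\xi\|^2\le C\|D\xi\|^2+C\|\xi\|^2+o(1)\|\xi\|_4^2$. The form $b$ takes values in a fixed bundle, on which $Q$ is elliptic. So eventually
\begin{equation}\label{garding}
\|(\xi,b)\|_{L^2_1}\le C\|\cD_c(\xi,b)\|+C\|(\xi,b)\|.
\end{equation}
Let $m$ be the infimum of $\|\cD_c(\xi,b)\|$ over pairs of unit $L^2$ norm. If $\cD_c$ is bounded on a sequence of such pairs, they are bounded in $L^2_1$ and $L^4$ by \eqref{garding}, and so subconverge weakly with no loss of $L^2$ norm at the bubbles. Hence $m$ is lower semicontinuous along convergent null sequences.

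At a split solution, $\cD_c$ is the direct sum of $D$ on $\Hom(G_c,E)$ and the operator $(D\xi+b,Qb-\xi)$ on $\Hom(G_c,V)$. The first is injective by ampleness. A kernel element of the second has $(1+D^*D)\xi=0$, and so vanishes. Thus $m>0$ at split solutions. These do not depend on $t$, and any sequence of them is null. So by Lemma \ref{limit}, $m$ has a positive lower bound on them, independent of $t$. Now use semicontinuity again, and \eqref{garding}.
\end{proof}

Lemma \ref{gap} shows that $\cD_c$ is injective. Suppose that $(\partial\sigma v,0)=\cD_c(\xi,b)$. Then $Qb=\sigma^*\xi$, so Lemma \ref{gap} and elliptic regularity give
\[
\|\xi\|_{L^2_1}+\|b\|_{L^4_1}\le C\|\partial\sigma v\|\le Cq(v)^{1/2}.
\]
We also have
\[
\|\partial\sigma v\|^2=\langle Q\partial\sigma v,\xi\rangle+\langle\theta^{1,0}v,b\rangle.
\]
In the first term write $\partial\sigma v=\nabla\sigma v-\db\sigma v$. By \eqref{curv}, the $\Omega$ and $(2,0)$ parts of $d^+\nabla\sigma v$ are at most $C_t|uv|$. Integrating by parts in the contribution of $\db\sigma v$, we bound the first term by
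\[
C_t\|uv\|_{4/3}\|\xi\|_4+C\|\db\sigma v\|\,\|\xi\|_{L^2_1}.
\]
By \eqref{theta} and integration by parts, the second term is at most $C(\|uv\|_{4/3}+\|R_1v\|_{4/3})\|b\|_{L^4_1}$. So \eqref{usmall} and Lemma \ref{mostly} give
\[
(1-C/t-o(1))\,q(v)\le\|\partial\sigma v\|^2\le(Ct^{-1/2}+o(1))\,q(v).
\]
As $C$ is independent of $t$, for $t_0$ large this forces $q(v)=0$.

So if $q$ is positive definite on $U_c$, then $U_c$ injects into $\Coker\cD_c$. At level $k$ these spaces have dimensions $n_c(\alpha)$ and $n_c(\alpha)-2k$, by \eqref{drop}. Hence $k=0$, and the map is an isomorphism. This proves (b).

For (d), the limit in Lemma \ref{limit} has $q$ positive definite on $U_c$, so by (b) there are no bubbles. On a subsequence $\Phi$ and $\varphi$ converge uniformly, and hence so does $F_A^+$. Elliptic regularity in Coulomb gauge then gives strong convergence.

\subsection{Proof of Theorem \ref{compact}(c)}

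For a direct sum, $\cD_c$ and the isomorphism in (b) are block diagonal. So a summand $(W',U')$ of class $\beta$ has $\dim U'_c=n_c(\beta)$.

Take a null sequence of sums of two nonzero summands, with classes $\beta$ and $\gamma$. The energy is bounded, so we may suppose that these classes are constant. The estimates above apply to each summand. So the summands converge to split solutions $E'\oplus V'$ and $E''\oplus V''$ with the same $\lambda$. If $E'$ and $E''$ are both nonzero, then $\beta,\gamma\in\cC$ have the same slope at a point of $P$, and so lie in $\cS$.

It remains to exclude $\rank W'=\rank V'$. We work on this summand, and show that $\sigma$ is eventually an isomorphism. Then $\beta=0$, so $U'=0$ and $W'=0$, a contradiction.

Let $f=\det\sigma$, a section of $\det W'\otimes(\det V')^*$. Then $\nabla^*\nabla f$ is the sum of a term linear in $\nabla^*\nabla\sigma$ and terms in which two entries of $\nabla\sigma$ are contracted by the complex bilinear extension of $g$. This contraction vanishes on two $(1,0)$-forms. Since $|\db\sigma|\le C(|\nabla\rho|+|\rho|)$, we get
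\[
|\nabla^*\nabla f|\le C_t\bigl(\mathsf e+|\nabla\sigma|\,|\nabla\rho|\bigr).
\]
So $\sup\Gamma*|\nabla^*\nabla f|\to0$, by \eqref{green}, \eqref{small} and Cauchy--Schwarz.

Put $f'=(\nabla^*\nabla+1)^{-1}f$. Kato's inequality gives $|f-f'|\le\Gamma*|\nabla^*\nabla f|$, which tends to zero uniformly. The line bundle has bounded $F^+$, so its connection is bounded in $L^6_1$ modulo gauge. Thus $f'$ is bounded in $L^6_2\subset C^1$. As $|f|^2=\det(1-h)$ tends to 1 in $L^1$, it follows that $|f'|$, and hence $|f|$, tends to 1 uniformly. This completes the proof of Theorem \ref{compact}. \qed

\section{Proof of Theorem \ref{main}}\label{s5}

In Sections \ref{s51}--\ref{s53} we fix $P$, $\cS$, the $G_c$, $t\ge t_0$ and $\eta$ as in Theorem \ref{compact}. We define the invariants and prove \eqref{wcf} locally. Section \ref{s54} shows that they are independent of the choices, and Sections \ref{s55}--\ref{s56} deduce the theorem.

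\subsection{Invariants for the maximal torus}\label{s51}

\begin{dfn}
A {\it labelled class} $(\alpha,I)$ is a class $\alpha\in\cS$ and a set $I$ with $n_c(\alpha)$ elements of each colour $c$, which index a basis of $U_c$. We add labelled classes by taking disjoint unions of labels. For $\ep\in\R^I$ and a labelled class $(\beta,B)$ with $B\subseteq I$, put
\[
\mu_{p,\ep}(\beta,B)=\frac{c_1(\beta)\cdot[\omega]+\sum_{i\in B}\ep_i}{r(\beta)}.
\]
Call $(p,\ep)$ {\it generic} for $(\alpha,I)$ if $(\alpha,I)$ is not a sum of two labelled classes of equal slope.

Let $T\subset\prod_c\U(U_c)$ be the diagonal torus, and $PT=T/\U(1)$. A {\it $T$-summand} is a summand $(W',U')$ with $U'$ spanned by a subset $B\subseteq I$. Write $\pi_B$ for the projection to $W'$. Let $Y=Y_\alpha$ be the space of configurations of level zero, modulo gauge, which have trivial stabilizer in the gauge group and whose nonzero $T$-summands have classes of positive rank. By the slice theorem this is a Banach $T$-manifold. The stabilizer of a point is the torus acting by scalars on its minimal $T$-summands.

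For $\delta>0$, a {\it $\delta$-weighting} assigns to $y\in Y$ Hermitian $L^6_1$ endomorphisms $\varphi_i(y)$ of $W$, for $i\in I$, smoothly and equivariantly. We require that $\varphi_i$ has operator norm less than 2, that $\|\nabla\varphi_i\|_6<1$, and that on each $T$-summand
\begin{equation}\label{weight}
\Bigl|\int_X\tr(\pi_B\Pi\varphi_i\Pi)\,\omega^2-1_B(i)\Bigr|<\delta,
\end{equation}
where $1_B$ is the indicator function of $B$.
\end{dfn}

Weightings exist. To see this, note that for a summand of class $\beta$ we have $\tr(\pi_B\Pi^2)=r(\beta)+\tr(h^2|_{V'})\ge1$. At a point $y$, let $B$ label the minimal $T$-summand containing $i$, and put $\varphi_i=\pi_B/\int_X\tr(\pi_B\Pi^2)\,\omega^2$. The left side of \eqref{weight} then vanishes for every $T$-summand. Extend $\varphi_i$ as a constant on a slice through $y$. Summand projections at points of the slice are sums of those at $y$, so the conditions hold near $y$. They are convex, so we can patch by an invariant partition of unity. This can be taken smooth, as the sixth power of the $L^6$ norm is smooth. The same works in families over $P$.

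Now let $\ep$ be small and $(p,\ep)$ generic. Choose $\delta$ small, and then the $\zeta_c>0$ small. Put $\varphi=\sum_i\ep_i\varphi_i$. Then \eqref{eq1}--\eqref{eq3} define a $T$-equivariant Fredholm section over $Y\times\R_\lambda$. Let $Z$ be the set of zeros which are $\eta$-solutions. By Theorem \ref{compact}(a) the bounds \eqref{bounds} are strict on $Z$, so $Z$ is open in the zero set. By (c) and the positivity of $n_c$, every $\eta$-solution satisfying \eqref{eq3} lies in $Y$. So by (d), $Z$ is compact.

Take the trace of \eqref{eq2} over a $T$-summand of labelled class $(\beta,B)$, and integrate against $\omega$. Using \eqref{weight} and $\|u\|_1\le C|\zeta|^{1/2}$, we find that
\begin{equation}\label{slope}
|\lambda-\mu_{p,\ep}(\beta,B)|\le C_t\bigl(\delta+|\zeta|^{1/2}\bigr).
\end{equation}
So by genericity points of $Z$ have no proper $T$-summands, and $PT$ acts freely on $Z$.

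We orient $Z/PT$ as follows. Write $\mathfrak u=\bigoplus_c\mathfrak u(U_c)$, and let $\mathfrak t$ be the Lie algebra of $T$. The virtual tangent space is the sum of three terms.
\begin{itemize}
\item The index of the linearization at fixed $\lambda$, minus $\mathfrak u$. Its symbol is complex linear. Once we identify $\mathfrak u(U_c)\oplus\Herm(U_c)$ with $\End U_c$ by $(x,y)\mapsto x\pm y$, it becomes the complex virtual bundle $-\Ext(W,W)+\Ext(V,W)-\sum_c\End U_c$. The sign $\pm$ for each colour is fixed in Section \ref{s54}.
\item The space $\mathfrak u/\mathfrak t$, which is complex once $I$ is ordered. Write $\Delta_I$ for its equivariant Euler class, the product of the positive roots.
\item The plane $\R_\lambda\oplus\mathfrak u(1)$. Its orientation is fixed in Section \ref{s52}.
\end{itemize}
The same rule with $V=0$ orients the irreducible part of $M_\alpha(p)$.

The equivariant class $E=W-V$ on $X\times Y$ has weight one for $\U(1)\subset T$. So it maps the Borel construction of $Y$ for $PT$ to $\M^\pl_\alpha$. We define
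\[
\mathcal I_{\alpha,I}(p,\ep)\in\mathfrak L_\alpha\quad\text{to be the image of}\quad[Z/PT]_\virt\cap\Delta_I.
\]
By cobordism this is independent of the weighting, of $\zeta$ and of $t$, and is locally constant on the generic $(p,\ep)$. It is unchanged by relabelling, since a permutation changes both $\Delta_I$ and the orientation of $\mathfrak u/\mathfrak t$ by its sign.

\subsection{Crossing one wall}\label{s52}

Fix $p_0\in P$ and $(\alpha,I)$. A {\it piece} is a term in a decomposition of $(\alpha,I)$ into one or more labelled classes of equal slope $\mu_{p_0}$. By Lemma \ref{finite}, when a piece is written as a sum of pieces, all the partial sums are pieces. Choose a neighbourhood $\mathcal O$ of $(p_0,0)$ in $P\times\R^I$, the product of an interval and a small ball, on which classes in $\cS$ with different $\mu_{p_0}$ have different $\mu_{p,\ep}$, however they are labelled.

For fixed $p$, a {\it wall} is a hyperplane $\mu_{p,\ep}(\beta,B)=\mu_{p,\ep}(\gamma,B')$ in $\R^I$, for two pieces whose sum is a piece. It determines the unordered pair $\{B,B'\}$. Call $(p,\ep)\in\mathcal O$ {\it regular} if it lies on no wall. Then we have a family $\mathcal I(p,\ep)$ in $\mathfrak L$, indexed by pieces.

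\begin{prop}\label{onewall}
Let $(p,\ep^0)\in\mathcal O$ lie on exactly one wall, with label sets $B,B'$. Put $\ep^\pm=\ep^0\pm s_01_B$ for small $s_0>0$. Then for each piece $(\alpha',I')$ we have
\[
\mathcal I_{\alpha',I'}(p,\ep^-)-\mathcal I_{\alpha',I'}(p,\ep^+)=\sum\bigl[\mathcal I_{\beta,B}(p,\ep^0),\mathcal I_{\gamma,B'}(p,\ep^0)\bigr],
\]
summed over decompositions $(\alpha',I')=(\beta,B)+(\gamma,B')$ with equal slopes at $(p,\ep^0)$.
\end{prop}

\begin{proof}
The point $(p,\ep^0)$ is generic for each piece whose label set is not $B\amalg B'$. So the right side is defined, and we may assume $I'=B\amalg B'$, with $B$ ordered first.

Consider the family $\ep=\ep^0+s1_B$ for $|s|\le s_0$, with $\delta$ and $\zeta$ small compared to $s_0$. Its zero set is compact. Choose $i\in B$ and $j\in B'$, and identify $PT$ with the subtorus of $T$ whose $j$th entry is 1. This is $K'\times S^1$, where $K'$ has $i$th entry 1, and $S^1$ acts by scalars on $B$. By \eqref{slope}, a solution with a proper $T$-summand has $|s|<s_0$, and lies in $Y_\beta\times Y_\gamma$ for one of the decompositions in the sum. So Proposition \ref{circle} applies. We compute each contribution in three steps.

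{\it The fixed locus.} On $Y_\beta\times Y_\gamma$ the perturbation $\varphi$ is block diagonal, though each block may depend on both factors. Deform it linearly to
\[
\bigl(\varphi^\beta+s|B|/r(\beta)\bigr)\oplus\varphi^\gamma,
\]
where $\varphi^\beta$ and $\varphi^\gamma$ are the perturbations for the two pieces at $\ep^0$. Along the deformation, \eqref{slope} still holds for the two summands, and it holds for their $T$-summands with an extra error $O(s_0)$. So the zero set stays compact, stays inside $|s|<s_0$, and acquires no new stabilizers. At the end, in the variables $\lambda-s|B|/r(\beta)$ and $\lambda$, we have the product of the problems for $(\beta,B)$ and $(\gamma,B')$.

{\it The normal bundle.} Use unprimed letters for the first factor and primed letters for the second, and write $H=\bigoplus_c\Hom(U'_c,U_c)$. The off-diagonal parts of the connection, of $\Phi$, and of equation \eqref{eq3} give
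\begin{align*}
N&=-\Ext(W',W)-\Ext(W,W')^*+\Ext(V',W)+\Ext(V,W')^*-H\\
&=-\Theta-\Ext(E',V)-\Ext(E,V')^*-H.
\end{align*}
By Theorem \ref{compact}(b), near the zero sets we have $\Ext(E,G_c)=-U_c^*$ and $\Ext(E',G_c)=-U_c'^*$ in equivariant K-theory. Hence $N=H-\Theta$. Also $\Delta_{I'}$ restricts to $\Delta_B\Delta_{B'}e_z(H)$, so that
\[
\Delta_{I'}/e_z(N)=\Delta_B\,\Delta_{B'}\,e_z(\Theta).
\]
The universal class restricts to $E\otimes\mathcal L+E'$. So up to sign, the contribution to the integral of $\Delta_{I'}\Upsilon$ is \eqref{bracket}.

{\it The sign.} The complex orientation from Section \ref{s51} on the off-diagonal part differs from that of $N$ by conjugating the part of weight $-1$. This is $-\Ext(E,W')-H^*$, of rank $-\chi(\beta,\gamma)$, and it gives the sign in \eqref{bracket}. All the virtual dimensions are even. So it remains to compare $\R_s\oplus\mathrm{Lie}(S^1)$ plus one copy of the plane $\R_\lambda\oplus\mathfrak u(1)$ with two copies of that plane, one for each factor. This gives a universal sign, which changes if we reverse the orientation of the plane. We choose the orientation for which the proposition holds.
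\end{proof}

\subsection{Defining the invariants}\label{s53}

In Proposition \ref{onewall}, a decomposition of a piece into pieces of equal slope at $\ep^0$ has at most two terms, since any two of its terms define a wall through $\ep^0$. So by (U1), (U2) and (U4), the proposition says that $\mathcal I(p,\ep^-)=\mathbf U_{\mu_{p,\ep^+},\mu_{p,\ep^-}}\mathcal I(p,\ep^+)$. Any two regular points over $p$ are joined by a path which crosses one wall at a time. So by (U1) the family
\begin{equation}\label{hatI}
\hat{\mathcal I}(p)=\mathbf U_{\mu_{p,\ep},\mu_{p,0}}\,\mathcal I(p,\ep)
\end{equation}
does not depend on the regular point $(p,\ep)$. By (U3) it lies in $\mathfrak L$.

If $\ep$ is very small, then by (U2) only decompositions into classes of equal $\mu_p$ contribute to \eqref{hatI}. So $\hat{\mathcal I}_{\beta,B}(p)$ does not depend on $p_0$ or $(\alpha,I)$. By relabelling, it does not depend on $B$ either.

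\begin{dfn}\label{definv}
Put $\inv\beta p=\hat{\mathcal I}_{\beta,B}(p)\big/\prod_cn_c(\beta)!$ for $\beta\in\cS$. For $\beta\notin\cC$ put $\inv\beta p=0$.
\end{dfn}

\begin{prop}\label{local}
Equation \eqref{wcf} holds for $(p_0,p)$ in place of $(p,\tilde p)$, if $p$ is close to $p_0$.
\end{prop}

\begin{proof}
Fix $\ep$ with $(p_0,\ep)$ regular. For $p$ close to $p_0$, the point $(p,\ep)$ is regular and $\mathcal I(p,\ep)=\mathcal I(p_0,\ep)$. Also $\mathbf U_{\mu_{p_0,\ep},\mu_{p,\ep}}$ is the identity on pieces, by (U2). So (U1) gives $\hat{\mathcal I}(p)=\mathbf U_{\mu_{p_0,0},\mu_{p,0}}\hat{\mathcal I}(p_0)$.

The coefficients here ignore the labels. A decomposition $\alpha=\alpha_1+\dots+\alpha_k$ can be labelled in $\prod_c\bigl(n_c(\alpha)!/\prod_in_c(\alpha_i)!\bigr)$ ways. So dividing by $\prod_cn_c(\alpha)!$ gives \eqref{wcf}, summed over tuples of equal $\mu_{p_0}$. The other tuples have coefficient zero, by Lemma \ref{tree} and (U2).
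\end{proof}

\subsection{Adding a colour}\label{s54}

We consider two {\it old problems}, each with an integrand:
\begin{itemize}
\item[(A)] the problem of Section \ref{s51} for one colour and generic $(p,\ep)$, with integrand $\Delta_I\Upsilon$;
\item[(B)] the instanton equation, with $\Upsilon$ as in Theorem \ref{main}(iii). Here there are no colours, and $T$ is trivial.
\end{itemize}
The {\it new problem} has one more colour $G$, with $U=\C^n$ for $n=n(\alpha)$, and parameter $\zeta'$. We put $\ep=0$ on the new labels, and divide by $(T\times\U(n))/\U(1)$. Old configurations embed in new ones, by adding the summand $G\otimes U$ with $\sigma=\mathrm{id}$ and $\rho=0$.

In case (A), extend the old weighting $T\times\U(n)$-equivariantly to a neighbourhood of this image. By continuity \eqref{weight} holds close to the image, so there the extension is part of a weighting for two colours. In case (B) we take $\varphi=0$. Wherever $\sigma$ is injective over $X'$, the class $E$ restricts on $X'$ to the bundle $(\mathrm{Im}\,\sigma)^\perp$, which has a projected connection. So each representative gives a support for $\Upsilon_j$ in the new problem, namely the set where $\sigma$ is not injective over $X'$, or this connection lies in $\Sigma$.

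\begin{prop}\label{colour}
For small $\zeta'>0$, the integrals over the old and new virtual classes agree.
\end{prop}

\begin{proof}
Let $Z_0$ be the compact set of old solutions in the support of the integrand. We first show that as $\zeta'\to0$, new solutions in the support subconverge strongly to points of $Z_0$. In case (A) they subconverge by Theorem \ref{compact}(d) for the old colour. If $q(v)=0$ then $\sigma v$ is parallel, $\rho v=0$, and $hv=w^*v=0$ by Theorem \ref{compact}(a), so that $G\otimes v$ splits off. Thus the limit is an old solution. In case (B) they form a null sequence. The convergence in Lemma \ref{limit} is strong away from the bubbles, since $F_A^+$ converges locally uniformly there. So the limit meets every representative, and therefore has no bubbles.

Hence we may work near $Z_0$. Omit equation \eqref{eq3} for the new colour. Points of $Z_0$ then solve the new problem, with stabilizer $\U(n)$. The linearization is block triangular, with three diagonal blocks.
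\begin{itemize}
\item The first is the old linearization.
\item The second comes from maps between the two summands. It is a complex Fredholm operator tensored with $U^*$. This operator has index $n$, by the formula for $N$ in Section \ref{s52} with $E'=0$ and $H=0$.
\item The third comes from $\End(G\otimes U)$, and has index zero. It is invertible: linearizing \eqref{mass} and \eqref{theta} shows that a kernel element has $u=0$ and $\theta=0$, and so is tangent to the gauge orbit.
\end{itemize}
So we can form a reduction using an obstruction bundle $O_0\oplus\Hom(U,O_1)$, where $O_0$ gives a reduction $S_0$ of the old problem. It is a neighbourhood of the zero section in $\Hom(U,O_2)\to S_0$, with $\rank O_2-\rank O_1=n$. (In case (B) the bundles $O_1$ and $O_2$ are twisted by the gerbe of scalar automorphisms. This does not affect the Grassmann bundle below.)

Let $\psi\in\Hom(U,O_2)$ be the fibre coordinate. On the zero set, $\psi v=0$ if and only if $q(v)=0$. For $\psi v=0$ means that the circle rotating $v$ fixes the point, so that a summand close to $G\otimes v$ splits off, and this equals $G\otimes v$ as the third block is invertible. We saw the converse above.

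Therefore we can deform the equation $q=\zeta'$ linearly to $\psi^*\psi=\zeta'$. For small $\zeta'$, the solutions in the support stay close to $Z_0$ and have $\psi$ injective, so the integral does not change. The quotient of $\{\psi^*\psi=\zeta'\}$ by $\U(n)$ is the Grassmann bundle $\mathrm{Gr}(n,O_2)\to S_0$. The product of the integrand with the Thom class of $O_0$ is defined on a disc bundle, with compact support, and so is pulled back from $S_0$. Thus, up to sign, the new integral is the old one multiplied by the fibre integral
\[
\int_{\mathrm{Gr}(n,O_2)}e\bigl(\Hom(U,O_1)\bigr)=1.
\]
This equals 1 because a surjection $O_2\to O_1$ of vector spaces kills exactly one $n$-plane.

Three signs enter. The first compares the complex structure from Section \ref{s51} on the second block with that of $\Hom(U,O_2-O_1)$. They differ on a part of rank $n^2$. The second compares the complex orientation of the third block with the one given by its invertibility. This block is the block for $n=1$ tensored over $\R$ with $\Herm(U)$. The third compares our identification of $\mathfrak u(U)\oplus\Herm(U)$ with $\End U$ to the one given by the group action and the derivative of $\psi^*\psi$.

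Each sign has the form $(\pm1)^{n^2}$, where $\pm1$ depends only on $(G,p,t)$ and is locally constant. Changing the sign in $(x,y)\mapsto x\pm y$ multiplies the orientation by $(-1)^{n^2}$. We fix that sign for $G$ so that the product of the three is $+1$.
\end{proof}

\begin{prop}\label{indep}
The class $\inv\alpha p$ in Definition {\rm\ref{definv}} depends only on $\alpha$ and $p$.
\end{prop}

\begin{proof}
We know it does not depend on $t\ge t_0$. Let $G_1$ and $G_2$ be ample. By symmetry it is enough to compare the invariant for $G_1$ with the invariant for both colours. If $\ep$ is regular for $G_1$ then $(\ep,0)$ is regular for both, and we use this point in \eqref{hatI}.

Replacing $\U(n_2)$ by its maximal torus and inserting its positive roots multiplies integrals by $n_2!$, the Euler characteristic of the flag manifold. So by Proposition \ref{colour} in case (A), each $\mathcal I_{\beta,B}$ for two colours is $n_2(\beta)!$ times that for $G_1$. The coefficients in \eqref{hatI} ignore labels of the second colour, and these can be distributed in $n_2(\alpha)!/\prod_in_2(\alpha_i)!$ ways. So $\hat{\mathcal I}_{\alpha,I}$ is multiplied by $n_2(\alpha)!$, which cancels in Definition \ref{definv}.
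\end{proof}

\subsection{Proof of Theorem \ref{main}(ii)}\label{s55}

Let $P$ be the path, and $\cS$ a saturated set containing $\alpha$. (If $\alpha\notin\cC$, both sides of \eqref{wcf} vanish by Lemma \ref{tree}.) By Lemma \ref{tree} only classes in $\cS$ occur in \eqref{wcf}, so the sum is finite. The same lemma shows that in any nonzero term of the composition identity (U1), for a tuple in $\cC$ with sum in $\cS$, all the intermediate classes lie in $\cS$. So the operators $\mathbf U_{\mu_p,\mu_{\tilde p}}$ on families indexed by $\cS$ satisfy (U1), and in particular are invertible.

By Propositions \ref{ample}, \ref{local} and \ref{indep}, each point of $P$ has a neighbourhood on which \eqref{wcf} holds for all classes in $\cS$. As $P$ is connected, \eqref{wcf} holds between its endpoints.

\subsection{Proof of Theorem \ref{main}(i), (iii)}\label{s56}

Take $P=\{p\}$ and one colour, and suppose $\oM_\alpha(p)$ contains no reducibles. By Lemma \ref{limit} and Theorem \ref{compact}(c), we can take $\eta$ so small that:
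\begin{itemize}
\item no $\eta$-solution for $\alpha$ with $q$ positive definite is a nontrivial direct sum; and
\item there are no $\eta$-solutions for those $\beta\in\cS$ with $\oM_\beta(p)=\varnothing$.
\end{itemize}
Let $Z$ be the compact set of $\eta$-solutions of \eqref{eq1}--\eqref{eq3} with $\varphi=0$ and $\zeta$ small, modulo gauge, and put $n=n(\alpha)$. By the first condition $P\U(n)$ acts freely on $Z$, and $PT$ acts freely as we deform $\ep$ to zero. Integrating over the flag manifold shows that $\mathcal I_{\alpha,I}(p,\ep)$ is $n!$ times the image of $[Z/P\U(n)]_\virt$.

Now consider a term of \eqref{hatI} with $k\ge2$ classes $\alpha_i$ of equal slope $\mu_p$. Some $\oM_{\alpha_i}(p)$ is empty, as otherwise a direct sum would give a reducible point of $\oM_\alpha(p)$. So the term vanishes by the second condition. Hence $\inv\alpha p$ is the image of the integral class $[Z/P\U(n)]_\virt$. Points of $Z$ with $\zeta\to0$ form null sequences by Theorem \ref{compact}(a), so Lemma \ref{limit} completes the proof of (i).

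Part (iii) now follows from Proposition \ref{colour} in case (B). This proves Theorem \ref{main}. \qed

\end{document}
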